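\documentclass[aps,prb,onecolumn,amsmath,amssymb]{revtex4-2}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Anderson localization in high dimension beyond the Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model with box disorder of width $W$ on the hyper-cubic
lattice in large dimension $d$, and determine how it departs from the Bethe
lattice. Write $W=8d[\ln(4d\ln d)+\theta]$ and $\omega=2|E|/W$. We prove
exponential localization at energy $E$ for $\theta>f(\omega)$, where
$f(\omega)=\frac12\ln(1-\omega^2)-(1-\omega)(1+\artanh\omega)$. This line is
sharp for the mean participation volume of the eigenstates. Uniformly in the
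system size, that volume is $(1+o(1))\ln d/(\theta-f)$ above the line and
exceeds every power of $\ln d$ below it. The second term of $f$ comes from
interference around plaquettes and is absent on trees. At the band center it
lowers the line by $8d$, a relative correction of order $1/\ln d$ rather than
$1/d$. It also moves the maximum of the line from the band center to
$|E|\simeq0.67\,W/2$. The existence of extended states below the line is not
proved.
\end{abstract}

\maketitle

\section{Introduction}

Anderson localization (AL) is the suppression of quantum transport by a random
potential~\cite{anderson}. On $\mathbb{Z}^d$ it is known to occur at strong
disorder~\cite{fsam}, and absolutely continuous spectrum at weak disorder has
recently been announced for $d\ge3$~\cite{openai}. Much less is known about the
position of the boundary between the two regimes.

The usual guide is the Bethe lattice of branching number $K$. For box disorder
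and large $K$, the self-consistent theory~\cite{aat} places its band-center
transition at
\begin{equation}\label{eq:tree}
W_{\rm tree}\simeq4K\ln(W_{\rm tree}/2),
\end{equation}
with corrections much smaller than $K$ [Ref.~\cite{kai}, Eq.~(42)]. The leading
behavior $4K\ln K$ is a theorem~\cite{awtree,bapst}; see
also~\cite{parisi,al}.

Tarquini, Biroli and Tarzia~\cite{tbt} studied $d=3,\dots,6$ numerically. They
concluded that the Bethe lattice describes the limit $d\to\infty$, and they
fitted the approach to it by corrections in $1/d$, in particular
$W_c/(8d\ln2d)\simeq1-1.81/d$. Loop expansions~\cite{baroni} and
renormalization group schemes~\cite{akssv,sv} around the tree have been
developed since. Two questions remain open in this literature:
\begin{itemize}
\item[(a)] The best rigorous bound we know of on $\mathbb{Z}^d$ is
Schenker's~\cite{schenker}, $W_c\le(4e+o(1))\,d\ln d$. It exceeds the tree
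value with $K=2d-1$ by a factor $e/2$.
\item[(b)] The first effect of the loops of $\mathbb{Z}^d$ on the threshold has
not been computed. Interference between directed paths is well known in hopping
conduction~\cite{nss}, and it is included numerically in the forward
approximation~\cite{prs}. That approximation, however, misses even the leading
constant of Eq.~\eqref{eq:tree}~\cite{parisi}.
\end{itemize}

In this paper we prove localization down to an explicit line that lies below the
tree threshold by an amount proportional to $d$. We also prove that, as
$d\to\infty$, the mean size of the eigenstates has a simple pole on this line.
This identifies the loop correction. It is logarithmic in $d$, and it changes
the shape of the line in the energy--disorder plane.

The paper is organized as follows. Section~\ref{sec:model} defines the model and
states the results. Section~\ref{sec:path} proves a path bound for arbitrary
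hopping amplitudes. Section~\ref{sec:dec} combines it with a strong disorder
decimation to prove localization, and Sec.~\ref{sec:lower} proves the matching
lower bound. Section~\ref{sec:dim} compares the lattice with the tree, and
Sec.~\ref{sec:concl} concludes.

\section{The model}\label{sec:model}

Let $\Lambda$ be a finite subset of $\mathbb{Z}^d$, or the torus
$(\mathbb{Z}/L\mathbb{Z})^d$ with $L\ge5$. Let $A$ be its adjacency matrix and
$|x-y|$ the lattice distance. The Hamiltonian is $\mathcal{H}=-A+V$, with
independent $V_x$ uniform in $[-W/2,W/2]$. We assume $W\ge8d$ and set
\begin{equation}
\lambda=\ln\frac W2,\qquad \theta=\frac{W}{8d}-\lambda,\qquad
\omega=\frac{2|E|}{W}.
\end{equation}
The parameter $\theta$ increases with $W$. When it is bounded,
$W=8d[\ln(4d\ln d)+\theta+o(1)]$ and $\lambda\sim\ln d$.

\subsection{The eigenfunction correlator}

Consider more generally $M=\diag(\epsilon)-J$, with $J$ real symmetric and
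independent $\epsilon_x$ of densities $\rho_x$. Write $\rho=\prod_x\rho_x$. For
$\mathcal{H}-E$ we have $J=A$ and $\epsilon=V-E$. If $J_{xx}=0$, let $M^x$ be
$M$ with the site $x$ removed, let $j=(J_{xz})_{z\ne x}$, and define
\[
\Sigma_x=j\cdot(M^x)^{-1}j,\qquad F_x(x)=1,\qquad
F_x(y)=[(M^x)^{-1}j](y)\quad(y\neq x).
\]
A diagonal term $J_{xx}$ is simply added to $\Sigma_x$. Neither $\Sigma_x$ nor
$F_x$ depends on $\epsilon_x$, and $MF_x=(\epsilon_x-\Sigma_x)\delta_x$. The
correlator is
\begin{equation}\label{eq:Q}
Q(x,y)=\E\big[\rho_x(\Sigma_x)\,|F_x(y)|\big].
\end{equation}

Let $Z$ be the hypersurface of those $\epsilon$ for which $M$ has a
one-dimensional kernel, spanned by a unit vector $\psi$. Its normal is parallel
to $(\psi(z)^2)_z$. Let $\nu$ be its surface measure divided by
$(\sum_z\psi(z)^4)^{1/2}$. For a vector $c\ge0$, $D=\diag(c)$ and a function
$G\geq0$, the area formula gives
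\begin{equation}\label{eq:area}
\int d\epsilon\sum_kG(\epsilon+\mu_kc,\mu_k)
=\int\nu(d\epsilon^*)\,(\psi\cdot D\psi)\int d\mu\,G(\epsilon^*,\mu),
\end{equation}
where the $\mu_k$ are the transversal crossings of $Z$ by the line
$\epsilon+\mu c$.

The choice $c=\delta_x$ shows that $Q(x,y)=\int\rho\,|\psi(x)\psi(y)|\,d\nu$.
The choice $c=(1,\dots,1)$ then shows that, for the eigenpairs $(E_k,\psi_k)$
of $\mathcal{H}$,
\begin{equation}\label{eq:corr}
\E\sum_{E_k\in I}|\psi_k(x)\psi_k(y)|=\int_IQ_E(x,y)\,dE .
\end{equation}
On the torus we define
\begin{equation}
\chi=W\sum_yQ_E(0,y)
=\frac{W}{L^d}\,\E\sum_k\delta(E-E_k)\Big(\sum_x|\psi_k(x)|\Big)^2 .
\end{equation}
In the regime of Theorem~\ref{th:vol} the density of states is $(1-o(1))/W$, by
Eq.~\eqref{eq:window} below. So $\chi$ is asymptotically the mean, over the
eigenstates at energy $E$, of the participation volume $(\sum_x|\psi(x)|)^2$.

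\subsection{Main results}

Set $f(\omega)=-\infty$ for $\omega\ge1$, and for $0\le\omega<1$
\begin{equation}\label{eq:f}
f(\omega)=\tfrac12\ln(1-\omega^2)-(1-\omega)(1+\artanh\omega).
\end{equation}

\begin{theorem}\label{th:loc}
For every $\kappa\in(0,1)$ there is $d_0$ with the following property. If
$d\ge d_0$ and $\theta\ge\max\{f(\omega)+\kappa,-1/\kappa\}$, then for all
$\Lambda$ and $x\in\Lambda$
\[
W\sum_ye^{\kappa|x-y|/2\lambda}\,Q_E(x,y)\le3\lambda/\kappa .
\]
\end{theorem}

\begin{theorem}\label{th:vol}
Fix $\kappa\in(0,1)$ and let $d\to\infty$ with $|\theta|\le1/\kappa$ and
$\omega\le1-\kappa$. On the torus, uniformly in these parameters and in
$L\ge5$:
\begin{itemize}
\item[(a)] if $\theta\ge f(\omega)+\kappa$, then
$\chi=(1+o(1))\,\lambda/(\theta-f(\omega))$;
\item[(b)] if $\theta\le f(\omega)-\kappa$, then $\chi>\exp(\lambda^{1/3})$ for
large $d$.
\end{itemize}
\end{theorem}

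Since $L$ is arbitrary, the thermodynamic limit may be taken before
$d\to\infty$. The constants $C$ and the symbols $O$, $o$ are absolute in
Sec.~\ref{sec:path}, and depend only on $\kappa$ afterwards.

\section{A path bound for arbitrary hopping amplitudes}\label{sec:path}

The bound of this section is a self-avoiding walk expansion, as
in~\cite{schenker}. The difference is that it keeps the cutoff of strong
resonances, which is the origin of the constant $4$ in
Eq.~\eqref{eq:tree}~\cite{anderson,aat}. On a graph with loops the cutoff comes
from the following estimate. Let
\[
\mathcal{K}(\mu)=\frac{Y^2}{|\mu|(\mu^2+Y^2)},\qquad
P_s(\mu)=\frac{s}{\pi(\mu^2+s^2)}.
\]

\begin{lemma}\label{lem:pole}
Let $\zeta$ be a real rational function that maps the upper half-plane into
itself, with $\mathrm{Im}\,\zeta(is)\ge r/s$ for all $s>0$. Let
$b\in\mathbb{R}$, $u>0$ and $0<a=r/u\le Y$. Then
\[
\int\mathcal{K}(\mu)\,\one(|\zeta(\mu)-b|\le u)\,d\mu
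\le2\ln(Y/a)+C(a/Y)^{2/5}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal{S}=\{\mu:|\zeta(\mu)-b|\le u\}$. The harmonic measure of
$[b-u,b+u]$ seen from $\zeta(\tau)$ is a bounded harmonic function of $\tau$,
with boundary values $\one_{\mathcal{S}}$. Hence
\[
\int_{\mathcal{S}}P_s\le\frac2\pi\arctan\frac{u}{\mathrm{Im}\,\zeta(is)}
\le\frac2\pi\arctan\frac sa=\int_{|\mu|\ge a}P_s .
\]
The inequality between the outer terms therefore also holds for the mixture
$p(\mu)=2\int_0^{Y'}P_s(\mu)\,ds/s=\frac{2}{\pi|\mu|}\arctan(Y'/|\mu|)$. It
follows that
\[
\int_{\mathcal{S}}\mathcal{K}\le\int_{|\mu|\ge a}\mathcal{K}
+\int_{|\mu|\ge a}(p-\mathcal{K})_++\int_{|\mu|<a}(\mathcal{K}-p)_+ .
\]
The first term equals $\ln(1+Y^2/a^2)$. We have
$p-\mathcal{K}\le\min(|\mu|/Y^2,Y'/\mu^2)$ and $\mathcal{K}-p\le1/Y'$, so the
other two add up to at most $3(Y'/Y)^{2/3}+2a/Y'$. Take $Y'=Y^{2/5}a^{3/5}$.
\end{proof}

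\begin{lemma}\label{lem:path}
There are constants $w_0$, $C_0$ such that the following holds for $w\ge w_0$.
Suppose $J_{xx}=0$, $|J_{xz}|\le2$ and $\sum_zJ_{xz}^2\le w$. Let the
$\epsilon_z$ be independent and uniform on arbitrary intervals of length at
least $2w$. Put
\[
\varphi(t)=\frac{2t}{w}\Big(\ln\frac wt+\frac{C_0}{\ln w}\Big),\qquad
T(x,y)=\sum_{x=x_0,\dots,x_s=y}\ \prod_{i<s}\varphi(|J_{x_ix_{i+1}}|),
\]
where the sum is over sequences of distinct sites. Then for all
$b\in\mathbb{R}$ and $u\ge w$
\begin{equation}\label{eq:path}
\E\big[|F_x(y)|;\ |\Sigma_x-b|\le u\big]
\le\Big(1+\frac{\ln(u/w)}{\ln w}\Big)T(x,y).
\end{equation}
In particular $Q(x,y)\le T(x,y)/2w$.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{eq:Q} and \eqref{eq:path}. We prove
\eqref{eq:path} by induction on the number of sites, for all choices of the
intervals at once. The case $x=y$ is trivial. Let $x\ne y$, and write $T_z$ for
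$T(z,y)$ computed without the site $x$.

Put $c_z=j_z^2$, $D=\diag(c)$, $Y=w^{-1/2}$ and $M(\tau)=M^x+\tau D$. Eliminate
the sites with $c_z=0$ by a Schur complement, and diagonalize the result
relative to $D$. Almost surely the poles are simple, and
\begin{equation}\label{eq:poles}
\Psi(\tau):=[M(\tau)^{-1}j](y)=\sum_k\frac{(j\cdot v_k)\,v_k(y)}{\tau-\mu_k},
\qquad j\cdot M(\tau)^{-1}j=\sum_k\frac{(j\cdot v_k)^2}{\tau-\mu_k},
\end{equation}
where $M(\mu_k)v_k=0$ and $v_k\cdot Dv_k=1$. Since $F_x(y)=\Psi(0)$,
\begin{equation}\label{eq:split}
|F_x(y)|\le\sum_k|j\cdot v_k|\,|v_k(y)|\,\mathcal{K}(\mu_k)
+|\mathrm{Re}\,\Psi(iY)| .
\end{equation}

\emph{Near poles.} By \eqref{eq:area}, applied without the site $x$, the first
term of \eqref{eq:split} contributes
\begin{equation}\label{eq:near0}
\int\nu(d\epsilon^*)\,|j\cdot\psi|\,|\psi(y)|\int d\mu\,\mathcal{K}(\mu)\,
\rho(\epsilon^*-\mu c)\,\one(|\zeta(\mu)-b|\le u).
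\end{equation}
Here $\zeta(\mu)=j\cdot(M^x(\epsilon^*)-\mu D)^{-1}j$. It has a pole $-r/\mu$,
with $r=(j\cdot\psi)^2/(\psi\cdot D\psi)$. Lemma~\ref{lem:pole} applies with
$\min(r,1)$ in place of $r$, and gives
\begin{equation}\label{eq:l1}
|j\cdot\psi|\int\mathcal{K}\,\one(|\zeta-b|\le u)\,d\mu
\le\big(2\ln(Yu)+Cw^{-1/5}\big)\sum_z|j_z\psi(z)| .
\end{equation}
For $r\ge1$ this is the triangle inequality. For $r<1$ we use
$|j\cdot\psi|=\sqrt r\,(\psi\cdot D\psi)^{1/2}\le\sqrt r\sum_z|j_z\psi(z)|$,
and the fact that $\sqrt r\,(B+2\ln(1/r))$ increases on $(0,1]$ when $B\ge4$.

For $|\mu|\le w^{-1/4}$ we have
$\rho(\epsilon^*-\mu c)\le\exp(w^{-1/4})\,\tilde\rho(\epsilon^*)$. Here
$\tilde\rho$ is the uniform density obtained by enlarging each interval by
$w^{-1/4}c_z$ on both sides, and we used $\sum_zc_z\le w$. We apply
\eqref{eq:l1} and then the induction hypothesis for $\tilde\rho$.

For $|\mu|>w^{-1/4}$ we drop the indicator and apply the induction hypothesis to
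the shifted intervals. The integral of $\mathcal{K}$ over this range is at most
$w^{-1/2}$. Altogether, \eqref{eq:near0} is at most
\begin{equation}\label{eq:near}
\sum_z\frac{|j_z|T_z}{w}\Big[\frac12\ln w+\frac32\ln\frac uw+Cw^{-1/5}\Big].
\end{equation}

\emph{Far poles.} We have $\Psi(iY)=\sum_zj_zM(iY)^{-1}(z,y)$. Fix $z$ with
$j_z\neq0$ and put $a=Yc_z$. Keep the shift $ia$ at $z$, and shift the other
sites by $\tau c$. The $(z,y)$ entry of the inverse is then
\[
\frac{F_z^\tau(y)}{\epsilon_z-\Sigma_z^\tau+ia},
\]
where the superscript refers to the shifted model without $x$.

As in \eqref{eq:poles}, $F_z^\tau(y)$ and $\Sigma_z^\tau$ are bounded at
infinity and have only simple real poles. Every pole of the former is a pole of
the latter, and $\mathrm{Im}\,\Sigma_z^\tau\le0$ when $\mathrm{Im}\,\tau\ge0$.
So the entry is bounded and analytic in the upper half-plane, and Poisson's
formula gives
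\[
|\mathrm{Re}\,M(iY)^{-1}(z,y)|\le\int d\tau\,P_Y(\tau)\,|F_z^\tau(y)|\,
\frac{|\epsilon_z-\Sigma_z^\tau|}{(\epsilon_z-\Sigma_z^\tau)^2+a^2}.
\]

Average the last factor over $\epsilon_z\in[b_z-\ell,b_z+\ell]$, where
$\ell\geq w$. The result is at most $\ell^{-1}\ln(1+\ell/a)$. If
$|\Sigma_z^\tau-b_z|>\ell$, it is also at most
$\ell^{-1}\artanh(\ell/|\Sigma_z^\tau-b_z|)$. Hence it is bounded by
\[
\frac1\ell\int_0^{\ln(1+\ell/a)}
\one\big(|\Sigma_z^\tau-b_z|\le\ell\coth t\big)\,dt .
\]
The induction hypothesis and $\int_0^\infty\ln\coth t\,dt=\pi^2/8<2$ now give
\[
\E|\mathrm{Re}\,M(iY)^{-1}(z,y)|\le\frac{T_z}{\ell}
\Big[\ln\Big(1+\frac\ell a\Big)\Big(1+\frac{\ln(\ell/w)}{\ln w}\Big)
+\frac2{\ln w}\Big].
\]
The right side decreases in $\ell\ge w$. So the second term of \eqref{eq:split}
contributes at most
\begin{equation}\label{eq:far}
\sum_z\frac{|j_z|T_z}{w}\Big[\frac32\ln w-2\ln|j_z|+\frac{C}{\ln w}\Big].
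\end{equation}

The constants in \eqref{eq:near} and \eqref{eq:far} do not depend on $C_0$.
Since $T(x,y)=\sum_z\varphi(|j_z|)T_z$ and $2\ln(w/|j_z|)\ge\frac32\ln w$, the
sum of the two bounds gives \eqref{eq:path} if $C_0$ is large enough.
\end{proof}

\section{Strong disorder decimation}\label{sec:dec}

Applied directly with $J=A$, Lemma~\ref{lem:path} gives the tree condition
$\theta>0$. To see the interference we first eliminate the sites whose energies
are far from $E$. This is the decimation rule of the strong disorder
renormalization group~\cite{sdrg,tbt}, used here without truncation.

\subsection{The plaquette constant}

Let $w\ll W$. Choose an interval $\mathcal{I}\subset[-W/2,W/2]$ of length $2w$
that contains $[E-w,E+w]\cap[-W/2,W/2]$. Let
$\xi=\one(V\notin\mathcal{I})/(V-E)$, and let $\xi'$ be an independent copy.
Eliminating two opposite corners of a plaquette generates a hopping $\xi+\xi'$
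between the other two. Its mean modulus is $m/W$, where
\begin{equation}\label{eq:m}
m:=W\,\E|\xi+\xi'|
=2W\,\E|\xi|-4W\int_0^\infty\Prob(\xi>t)\,\Prob(\xi<-t)\,dt .
\end{equation}
The last term is the loss due to corners of opposite sign. Because
$4pq\le p+q$ when $p+q\le1$, Eq.~\eqref{eq:m} implies $m\ge W\,\E|\xi|$.

Let $\omega\le\omega_0<1$ and $A_\pm=(1\pm\omega)W/2$. Then
$W\,\E|\xi|=\ln(A_+A_-/w^2)$, and the two probabilities in \eqref{eq:m} are
$(\min(1/t,A_\pm)-w)_+/W$. Moreover
\[
\int_0^\infty\min(1/t,A_+)\min(1/t,A_-)\,dt=A_-\Big(2+\ln\frac{A_+}{A_-}\Big)
=W(1-\omega)(1+\artanh\omega).
\]
Therefore
\begin{equation}\label{eq:const}
\ln w+\frac m4=\lambda+f(\omega)+O\Big(\frac wW\ln\frac Ww\Big).
\end{equation}

For $\omega>\omega_0$ and $w/W$ small, we have
$W\,\E|\xi|\le\ln(2W/w)+\ln((1-\omega_0)W/2w)$. Hence
\begin{equation}\label{eq:edge}
\ln w+\frac m4\le\lambda+\tfrac12\ln\big(4(1-\omega_0)\big).
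\end{equation}

\subsection{Proof of Theorem~\ref{th:loc}}

Take $w=W\lambda^{-1/3}$ and $0\le\alpha\le\kappa/2\lambda$, and put
\[
g=\frac{8d\lambda}{W}=\frac{\lambda}{\lambda+\theta},\qquad
\beta=\frac{2d}{w}=O(\lambda^{-2/3}),\qquad
\tilde f=\max\{f(\omega),-\kappa-1/\kappa\}.
\]
Choosing $\omega_0$ close to $1$ in \eqref{eq:const} and \eqref{eq:edge}, we
obtain $\ln w+m/4\le\lambda+\tilde f+o(1)$ for all $E$. Also
$m=O(\ln\lambda)$.

\emph{Decimation.} Fix $x$ and let $S=\{x\}\cup\{z:V_z\in\mathcal{I}\}$. Outside
$S$ we have $|\epsilon_z|\ge w$, so the Schur complement onto $S$ is given by a
convergent Neumann series. Its off-diagonal hopping amplitudes satisfy
\begin{equation}\label{eq:J}
|J_{zz'}|\le A_{zz'}+|h_{zz'}|+\sum_{k\ge3}(A^k)_{zz'}\,w^{1-k},\qquad
h_{zz'}=\sum_{\substack{a\in\Lambda\setminus S\\ a\sim z,\ a\sim z'}}
\frac1{\epsilon_a}.
\end{equation}
We call the common lattice neighbors of $z$ and $z'$ their \emph{corners}.

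Condition on $S$ and on the potentials outside $S$. Then $J$ is fixed, and its
diagonal only shifts the intervals of the remaining potentials. Its off-diagonal
entries are at most $1+o(1)$ in modulus, with absolute row sums at most
$2d/(1-\beta)$. So Lemma~\ref{lem:path} applies. We use it with $u=W/2$, for
which the prefactor in \eqref{eq:path} is $1+o(1)$.

Outside $S$, the function $|F_x|$ is bounded by $\sum_{k}(A/w)^k$ applied to
$|F_x|\one_S$. By \eqref{eq:Q},
\begin{equation}\label{eq:ann}
W\sum_ye^{\alpha|x-y|}Q(x,y)\le(1+o(1))\sum_{s\ge0}\ \sum_{x_1,\dots,x_s}
\E\prod_{i<s}\one(x_{i+1}\in S)\,e^{\alpha|x_i-x_{i+1}|}
\varphi(|J_{x_ix_{i+1}}|),
\end{equation}
where $x_0=x$ and the $x_i$ are distinct.

\emph{Weights of the steps.} The function $\varphi$ is increasing and
subadditive on $[0,2]$. So the three terms of \eqref{eq:J} split each step into
a single, a double or a long step. Each new site lies in $S$ with probability
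$2w/W$, and
\[
\frac{2w}{W}\varphi(t)=\frac{4t}{W}\Big(\ln\frac wt+O(1/\lambda)\Big).
\]
We now sum the weights of the steps out of a given site, omitting the factors
$e^\alpha$.
\begin{itemize}
\item[(1)] Single steps have total weight at most $(g/\lambda)(\ln w+o(1))$.

\item[(2)] Long steps have total weight at most
$Cg\sum_{k\ge3}k\beta^{k-1}=O(\lambda^{-4/3})$. This remains true with the
factors $e^{k\alpha}$.

\item[(3)] Call a double step \emph{fresh} if it has two corners and neither is
a corner of an earlier double step. Given that all the $x_i$ lie in $S$, the
amplitudes $h$ of the fresh steps are independent. Each is distributed as
$\xi+\xi'$, as $\xi$, or is zero, according to how many of its corners lie on
the path or outside $\Lambda$. In all cases $\E|h|\le m/W$. Since
$t\ln(w/t)\le t\ln(wW)+1/W$, a fresh step has mean weight at most
$(4/W^2)(2\lambda m+C)$. There are at most $2d^2$ choices, so the total is at
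most $(g^2/4\lambda)(m+o(1))$.

\item[(4)] For the other double steps we use $|h|\le2/w$, which gives a weight
at most $16\lambda/(Ww)$. Let $n_i$ be the number of neighbors of $x_i$ that are
corners of earlier double steps. There are at most $2d(n_i+1)$ such steps out of
$x_i$, with total weight at most $8(n_i+1)/w$.
\end{itemize}

\emph{Summation.} The $x_i$ are distinct, and a corner has $2d$ neighbors. Thus
$\sum_in_i$ is at most $4d$ times the number of double steps. Multiply the
weight of step $i$ by $e^{-32n_i/w}$, and the weight of every double step by
$e^{64\beta}$. This does not decrease the weight of any path.

Given the past, the modified weights out of $x_i$, now with the factors
$e^\alpha$, add up to at most
\[
(\Gamma+16n_i/w)\,e^{-32n_i/w}\le\Gamma,\qquad
\Gamma=1+\alpha-\frac{\min(\theta,1/\kappa)-\tilde f+o(1)}{\lambda}.
\]
Here we used $\ln w+m/4\le\lambda+\tilde f+o(1)$ and the fact that the bounds
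(1)--(3) increase with $g$. Summing the steps from the last to the first, we
obtain
\begin{equation}\label{eq:upper}
W\sum_ye^{\alpha|x-y|}Q(x,y)\le\frac{1+o(1)}{1-\Gamma}.
\end{equation}
The choice $\alpha=\kappa/2\lambda$ proves Theorem~\ref{th:loc}. \qed

\section{Lower bound on the participation volume}\label{sec:lower}

We now work on the torus, with $|\theta|\le1/\kappa$ and $\omega\le1-\kappa$.
Put
\[
X=\exp(\lambda^{1/3}),\qquad N=\lambda^{3/2},\qquad w=W/X^{21}.
\]
Note that $N=X^{o(1)}$ and $X=W^{o(1)}$.

\begin{proposition}\label{prop:low}
If $\chi\le X$, then uniformly for $0\le n\le N$
\[
W\sum_{|y|=n}Q(0,y)\ge(1-o(1))
\exp\Big[\frac n\lambda\big(f(\omega)-\theta-o(1)\big)\Big].
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:vol}]
For (a), apply \eqref{eq:upper} with $\alpha=0$, and with $\kappa$ reduced so
that $\tilde f=f$. This is the upper bound, and it shows that $\chi\le X$.
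Summing Proposition~\ref{prop:low} over $n\le N$ gives the lower bound, since
$N/\lambda\to\infty$.

For (b), suppose that $\chi\le X$. The case $n=\lfloor N\rfloor$ then gives
$\chi\ge\exp(\kappa\lambda^{1/2}/2)>X$, a contradiction.
\end{proof}

The rest of this section proves the proposition.

\subsection{Skeletons}

Let $y$ have $n\geq1$ coordinates equal to $\pm1$ and the others zero. The
shortest paths from $0$ to $y$ fill an $n$-dimensional cube. The \emph{level} of
a point $u$ of this cube is $|u|$.

A \emph{skeleton} is a sequence $0=x_0,\dots,x_s=y$ in the cube whose steps add
one new coordinate (single steps) or two (double steps). Let $R$ consist of the
skeleton and the corners of its double steps, so that $|R|\le3N$.

To each skeleton we attach the following event: $|\epsilon|\le w$ on the
skeleton, and $|\epsilon|>w$ at all other points of the cube within distance two
of it. On this event $x_{k+1}$ can be read off from the configuration. Among the
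points of the cube within distance two of $x_k$, above $x_k$ and with
$|\epsilon|\le w$, it is the one of lowest level. So the events of different
skeletons are disjoint, and we may add their contributions to
$Q(0,y)=\int\rho\,|\psi(0)\psi(y)|\,d\nu$.

Fix a skeleton. We integrate first outside $R$, then over the corners, and
finally over the skeleton.

\subsection{The sites outside $R$}

Shift the potentials of all neighbors of a site $v$ by $\tau$. As in
\eqref{eq:poles}, $\Sigma_v$ becomes $\sum_kr_k/(\tau-\mu_k)$, with $r_k\ge0$
and $\sum_kr_k=2d$. By Boole's identity, its modulus exceeds $t$ on a set of
$\tau$ of measure $4d/t$.

For $|\tau|\le W/4d$, all the shifted densities are dominated by one function of
total mass $(1+1/2d)^{2d}\le e$. Averaging over these $\tau$ gives
$\Prob(|\Sigma_v|>t)\le8e\,d^2/(tW)$. Hence
\begin{equation}\label{eq:window}
\Prob(|E+\Sigma_v|>W/2)\le C\lambda^{-2}.
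\end{equation}
This settles the case $n=0$. It also shows that, with probability $1-o(1)$,
$|E+\Sigma_v|\le W/2$ for all $v\in R$.

Suppose that $a$ and $v$ differ in $k\le N+1$ coordinates. Permutation symmetry
and $\chi\le X$ give
\begin{equation}\label{eq:sym}
\E\big[|F_v(a)|;\ |E+\Sigma_v|\le W/2\big]=WQ(v,a)\le X\big/\tbinom dk
\le X(CN\lambda/W)^k .
\end{equation}

Eliminating the sites outside $R$ produces the hopping $J^R=A+\Sigma^R$ on $R$.
For $u,v\in R$ put
\[
\mathsf{F}_{uv}=F_v(u),\qquad
\mathsf{K}_{uv}=\sum_{a\sim u,\ a\notin R}F_v(a).
\]
Since $MF_v$ vanishes outside $R$, we have $\mathsf{K}=\Sigma^R\,\mathsf{F}$.

Let $k=|u-v|$. Of the neighbors of $u$, at most $2d$ differ from $v$ in $k+1$
coordinates, $k$ differ in $k$ coordinates, and $k$ differ in $k-1$ coordinates.
Call the pair $(u,v)$ \emph{closed} if $k\le1$ or if $u,v$ are the two ends of a
double step. For a closed pair, the neighbors of the last kind belong to $R$ and
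do not enter $\mathsf{K}_{uv}$.

Put $\delta=X^2/W$. Equation~\eqref{eq:sym}, Markov's inequality and a union
bound over $9N^2$ pairs show that, with probability $1-o(1)$,
\[
|\mathsf{F}_{uv}|\le\delta^k,\qquad
|\mathsf{K}_{uv}|\le\begin{cases}X^2\delta^k&\text{for closed pairs},\\
X^2\delta^{k-1}&\text{otherwise}.\end{cases}
\]
The diagonal of $\mathsf{F}$ is $1$, so a Neumann series gives
$|(\mathsf{F}^{-1})_{uv}|\le2(6N\delta)^{|u-v|}$. Inserting these bounds in
$\Sigma^R=\mathsf{K}\mathsf{F}^{-1}$, and writing $\Theta=X^3$, we get
\begin{equation}\label{eq:JR}
\begin{aligned}
|J^R_{uv}|&\le\Theta\,(\Theta/W)^{(|u-v|-1)_+}&&\text{for all }u,v\in R,\\
|J^R_{uv}-1|&\le\Theta^2/W&&\text{if }|u-v|=1,\\
|J^R_{uv}|&\le\Theta^3/W^2&&\text{if $u,v$ are the ends of a double step.}
\end{aligned}
\end{equation}

The matrix $J^R$ depends only on the potentials outside $R$. The condition that
the skeleton event places on these potentials fails with probability
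$O(N^3w/W)=o(1)$. From now on we fix them so that this condition and
\eqref{eq:JR} both hold.

\subsection{The corners}

For a double step with corners $a,a'$ at level $l$, put
$h=1/\epsilon_a+1/\epsilon_{a'}$ and
$\sigma_l=1/|\epsilon_a|+1/|\epsilon_{a'}|$. For a level occupied by the
skeleton, put $\sigma_l=1/W$. Then $1/W\le\sigma_l\le2/w$ for all $l$.

We restrict each pair of corners to $|\epsilon_a|,|\epsilon_{a'}|>w$ and
$|h|\ge\sigma_l/X$. The mean of $|h|$ over this set is $(m-o(1))/W$. Here $m$ is
given by \eqref{eq:m} with the present $w$, and is of order $\lambda^{1/3}$.

Let $J_{ij}$ be the hopping between $x_i$ and $x_j$ after the corners are
eliminated. It is a sum over chains of corners. Fix $j$ and define, for
$u\in R$,
\[
\Phi(u)=X^4\prod_{|u|<l<|x_j|}(X^4\sigma_l).
\]
We claim that
\begin{equation}\label{eq:super}
|J^R_{ux_j}|+\sum_{v\ \rm corner}|J^R_{uv}|\,|\epsilon_v|^{-1}\Phi(v)
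\le\Phi(u).
\end{equation}
Indeed there are at most $N+1$ terms, and each is at most $\Phi(u)/X$:
\begin{itemize}
\item For the first term, and for $|u|<|v|<|x_j|$, this follows from the first
line of \eqref{eq:JR} and $\sigma_l\ge1/W$.
\item For $|v|\le|u|$ we have $\Phi(v)\le\Phi(u)$ and
$|J^R_{uv}/\epsilon_v|\le\Theta/w$.
\item For the remaining $v$ we have $|v|>|x_j|$. Then
$\Phi(v)/|\epsilon_v|\le1$, and $|J^R_{uv}|$ obeys the same bound as the first
term.
\end{itemize}
By iteration of \eqref{eq:super}, $\Phi(u)$ bounds the absolute sum of all
chains from $u$ to $x_j$. In particular $|J_{ij}|\le\Phi(x_i)$ for $i\le j$, and
$|J_{ii}|\le X^4$.

Let $t_k=J_{k,k+1}$. For a single step, \eqref{eq:JR} and \eqref{eq:super} give
$t_k=1+O(W^{-1/2})$. For a double step, its own two corners contribute $h$, up
to an error $W^{-2+o(1)}$. The direct term, the chains through one other corner
and the chains through several corners are all $O(W^{-2+o(1)})$. Hence
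$t_k=h\,(1+O(W^{-1/3}))$.

Finally, let $p=j-i-1\ge1$. Between $x_i$ and $x_j$ there are $p$ skeleton
levels and at most $p+1$ corner levels. Comparing $\Phi(x_i)$ with the product
of the $|t_k|$, and using $|h|\ge\sigma_l/X$, we find
\begin{equation}\label{eq:dom}
|J_{ij}|\le X^{10(p+1)}\,W^{-p}\prod_{k=i}^{j-1}|t_k|
\le\frac1X\,w^{-p}\prod_{k=i}^{j-1}|t_k| .
\end{equation}

\subsection{The skeleton}

We use the change of variables of Kunz and Souillard~\cite{ks}. Let
$\psi_i=F_0(x_i)$, so that $\psi_0=1$, and let $r_k=\psi_{k+1}/\psi_k$. Then
\begin{equation}\label{eq:eps}
\epsilon_i=\sum_jJ_{ij}\,\psi_j/\psi_i\qquad(0\le i\le s),
\end{equation}
where $\epsilon_0$ stands for $\Sigma_0$.

Put $w'=(1-2/\lambda)w$. Let $\mathcal{R}$ be the set of $r$ such that
$|t_k|/w'\le|r_k|\le w'/|t_k|$ for all $k$, and such that for no $i$ do both
$|t_ir_i|$ and $|t_{i-1}/r_{i-1}|$ exceed $w/\lambda$. On $\mathcal{R}$,
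Eq.~\eqref{eq:dom} shows that every term of \eqref{eq:eps} with $|i-j|\ge2$ is
at most $w/X$. Therefore $|\epsilon_i|\le w'+w/\lambda+X^4+Nw/X\le w$, as the
skeleton event requires. Equation~\eqref{eq:dom} also gives
\begin{equation}\label{eq:dom2}
|J_{ij}\psi_i\psi_j|\le|t_k\psi_k\psi_{k+1}|/X\qquad(i\le k<j,\ j-i\ge2).
\end{equation}

The Jacobian matrix $\partial\epsilon_i/\partial\ln|\psi_j|$, for $i,j\ge1$, is
$-\psi_i^{-2}\mathcal{L}_{ij}$. Here
$\mathcal{L}_{ij}=\psi_i(\diag\epsilon-J)_{ij}\psi_j$ is the matrix of the
quadratic form $\sum_{i<j}J_{ij}\psi_i\psi_j(q_i-q_j)^2$ with $q_0=0$. In the
variables $q_{k+1}-q_k$, Eq.~\eqref{eq:dom2} shows that its entries are
$t_k\psi_k\psi_{k+1}\,[\delta_{kl}+O(N^2/X)]$. Thus
\[
\det\mathcal{L}=(1+o(1))\prod_kt_k\psi_k\psi_{k+1}.
\]
In particular $\mathcal{L}$ is invertible, so $\epsilon$ determines $\psi$ and
the change of variables is injective on $\mathcal{R}$. The factors $\psi_k$
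cancel against $|F_0(y)|=|\psi_s|$. The integral over the skeleton is therefore
at least
\[
\frac{1-o(1)}{W^{s+1}}\int_{\mathcal{R}}\prod_k|t_k|\frac{dr_k}{|r_k|}.
\]

Without the second condition defining $\mathcal{R}$, this integral would be
$\prod_k4|t_k|\ln(w'/|t_k|)$. Under the normalized product measure, that
condition fails at a given $i$ with probability at most
$\eta=(\ln\lambda/\lambda)^2$. Each failure event is independent of all the
others but two. By the Lov\'asz local lemma~\cite{lll}, none occurs with
probability at least $(1-2\eta)^s$.

\subsection{Summation}

We now average over the corners, whose pairs are independent. A skeleton
contributes to $WQ(0,y)$ at least $1-o(1)$ times a product over its steps. A
single step gives the factor $(4/W)(\ln w-o(1))$. A double step gives the factor
$(8\lambda/W^2)(m-o(1))$, since $\ln(w'/|t_k|)\ge2\lambda-O(\lambda^{1/3})$ and
$m=O(\lambda^{1/3})$.

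There are $2^n\binom dn=(1-o(1))(2d)^n/n!$ choices of $y$. For each of them, a
given pattern of steps with $n_2$ double steps is realized by $n!/2^{n_2}$
skeletons. Hence $W\sum_{|y|=n}Q(0,y)\ge(1-o(1))\,z_n$, where $z_0=1$,
$z_1=a_1$, $z_n=a_1z_{n-1}+a_2z_{n-2}$, and
\[
a_1=\frac g\lambda\,(\ln w-o(1)),\qquad a_2=\frac{g^2}{4\lambda}\,(m-o(1)).
\]
Let $\gamma$ be the positive root of $\gamma^2=a_1\gamma+a_2$. By induction
$z_n\ge a_1\gamma^{n-1}$. Both $1-a_1$ and $a_2$ are $O(\lambda^{-2/3})$, so
Eq.~\eqref{eq:const} gives
\[
\gamma=a_1+a_2+O(\lambda^{-4/3})=1+\frac{f(\omega)-\theta+o(1)}{\lambda}.
\]
This proves Proposition~\ref{prop:low}. \qed

\section{Lattice versus tree: analysis of the dimensional dependence}
\label{sec:dim}

\subsubsection{The critical disorder at the band center}

The two theorems single out the line
\begin{equation}\label{eq:line}
W_*(\omega)=8d\,\big[\ln(4d\ln d)+f(\omega)+o(1)\big].
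\end{equation}
If the interference term of Eq.~\eqref{eq:m} is dropped, $f$ becomes
$\frac12\ln(1-\omega^2)$, and at $\omega=0$ one recovers Eq.~\eqref{eq:tree}
with $K\simeq2d$. On the lattice $f(0)=-1$ instead, so that
\[
W_*(0)=8d\,\ln\frac{W_*(0)}{2e}+o(d).
\]

Let $W_c$ be the disorder above which the band center is exponentially
localized. Theorem~\ref{th:loc} gives $W_c\le W_*(0)$. Taking $W_{\rm tree}$
from Eq.~\eqref{eq:tree}, we conclude that
\[
W_c\le W_{\rm tree}-(8-o(1))\,d,\qquad
\frac{W_c}{W_{\rm tree}}\le1-\frac{1-o(1)}{\ln d}.
\]
The critical disorder therefore has no expansion in powers of $1/d$ around its
Bethe lattice value. This conclusion needs no information about the delocalized
phase.

\subsubsection{Energy dependence}

From Eq.~\eqref{eq:f},
\[
f'(\omega)=\artanh\omega-\frac{\omega^2}{1-\omega^2},\qquad
f''(\omega)=\frac{1-2\omega-\omega^2}{(1-\omega^2)^2}.
\]
So the band center is a local \emph{minimum} of $f$. There is a unique maximum,
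at $\omega_*\simeq0.669$, with $f_*\simeq-0.895$. The function
$\frac12\ln(1-\omega^2)$, by contrast, is largest at the center.

For fixed $\theta>f_*$, Theorem~\ref{th:vol}(a) shows that the eigenstates with
the largest mean participation volume lie near $E=\pm\omega_*W/2$. For
$-1<\theta<f_*$, which is a range of disorder of width about $0.84\,d$, the band
center is exponentially localized and has $\chi=O(\ln d)$. At the same disorder,
in two bands around $\pm\omega_*W/2$, $\chi$ exceeds every power of $\ln d$.

\subsubsection{Complete localization}

If $\theta\ge f_*+\kappa$, Theorem~\ref{th:loc} holds at all energies.
Integrating it with Eq.~\eqref{eq:corr} gives
\[
\E\sum_k|\psi_k(x)\psi_k(y)|\le C\lambda\,e^{-\kappa|x-y|/2\lambda}
\]
in every finite volume. Such a uniform bound implies that the operator on
$\mathbb{Z}^d$ has almost surely pure point spectrum and is exponentially
dynamically localized~\cite{ks,awbook}. For large $d$, complete localization
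thus holds whenever
\[
W\ge8d\,\big[\ln(4d\ln d)-0.89\big].
\]
This replaces the leading constant $4e$ of Ref.~\cite{schenker} by $8$, and it
goes below the tree threshold at the next order.

\section{Conclusion, physical picture and perspectives}\label{sec:concl}

We end with the interpretation of the results and with what they leave open.
\begin{itemize}
\item \textbf{Why the loops survive at large $d$.} A plaquette is not a rare
excursion of a path: almost every pair of consecutive steps is one half of a
plaquette. Along the paths that dominate the correlator, the energy denominators
are spread over a logarithmic range of length about $\ln W$. A fraction of order
$1/\ln W$ of them is therefore of order $W$, and at those sites the other half
of the plaquette competes on equal terms. The two halves interfere destructively
when their denominators have opposite signs. This is most likely at the band
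center, which explains why $f$ has a local minimum there.

\item \textbf{What is not proved.} Theorem~\ref{th:vol} locates the line on
which the participation volume diverges on the scale $\ln d$. It does not show
that $\chi$ is infinite below the line at fixed $d$, so for the true critical
disorder we have only the upper bound. We conjecture that Eq.~\eqref{eq:line} is
also the true mobility edge. The model would then have four mobility edges for
$-1<\theta<f_*$. Our results say nothing about critical exponents at fixed $d$.

\item \textbf{Higher orders.} We expect the next term to involve the six
shortest paths across a three-dimensional cube, and to be of relative order
$1/\ln^2d$. Convergence is slow: for $d=6$ the equation $W=8d\ln(W/2e)$ gives
$W\simeq163$, about twice the value $83.5$ measured in~\cite{tbt}. An expansion
around the Bethe lattice will have to resum these logarithmic terms before it
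can reach corrections of order $1/d$ to the critical disorder.
\end{itemize}

\end{document}
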